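\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand\dfn{\textbf}
\newcommand\Aff{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\Gm{\mathbb G_m}
\newcommand\cO{\mathcal O}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\minus{\smallsetminus}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Vect{\operatorname{Vect}}
\newcommand\CH{\operatorname{CH}}
\renewcommand\labelenumi{(\alph{enumi})}

\begin{document}

\title[Projective modules over graded rings]{Projective modules over
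polynomial rings\\ and graded rings in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the projective modules of every rank over a nonnegatively
graded commutative $\QQ$-algebra, such as a polynomial ring over an
arbitrarily singular base, in terms of the degree zero subring and
stable $K$-theory.  A module is determined by its reduction to degree
zero and its class in~$K_0$.  The only constraint on the class of a
module of rank~$r$ is that its exterior powers vanish above~$r$.

It follows that a projective module is cancellative exactly when its
reduction is.  For polynomial rings, this removes the hypothesis on the
rank from results of [Plumstead 1983], [Rao 1988] and [Wiemers 1993].
We also show that the Euler class is the only new obstruction to
splitting off a free summand, and that injective stability for~$K_1$ is
decided in degree zero.  For monoid rings, this settles in
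characteristic zero the injective counterpart of the surjective
stability theorem of [Gubeladze 2018].

The proof applies $\Aff^1$-obstruction theory to the \'etale
neighborhoods of a singular cylinder in a smooth one.  The main step is
a rigidity theorem, which says that torsion obstructions disappear as
the neighborhood shrinks.
\end{abstract}

\maketitle

{\small\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and statement of results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A projective module $P$ over a polynomial ring $R[t]$ has two evident
invariants: the $R$-module $P/tP$ and the class $[P] \in K_0(R[t])$.
When $R$ is smooth over a field, the first determines~$P$, by theorems
of Quillen, Suslin and Lindel \cite{Qui,Sus76,Lin81}.  When $R$ is
singular, the second carries new information, which in characteristic
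zero can be computed from differential forms \cite{CHWW}.  But $K_0$ is
a stable invariant.  Over a general ring it says little about modules
whose rank is small compared to the dimension.

Our purpose is to show that in characteristic zero these two invariants
are complete, in every rank and every dimension, and to determine which
values they take.  The same holds for all nonnegatively graded rings.
The rest of this section states the results and relates them to earlier
work.

All rings are commutative, and all projective modules are finitely
generated of constant rank.  A \dfn{graded ring} is a ring $A =
\bigoplus_{i \geq 0} A_i$, with no finiteness assumed and with $A_0$
arbitrary.  For modules, matrices and $K$-theory classes over~$A$, a
subscript~$0$ denotes reduction modulo $\bigoplus_{i>0} A_i$.

\subsection{The cancellation problem}

A projective $A$-module $P$ is \dfn{cancellative} if $P \oplus A^n
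\cong Q \oplus A^n$ implies $P \cong Q$.  Bass proved this when $A$ is
noetherian and the rank of~$P$ exceeds $\dim A$ \cite{Bass}.  The
problem for polynomial rings is to what extent the variables can be
ignored.

Let $R$ be noetherian of dimension~$d$.  Projective modules of rank
greater than~$d$ are cancellative over $R[t]$ by Plumstead \cite{Plu},
over $R[t_1,\ldots,t_m]$ by Rao \cite{RaoA}, and over Laurent
polynomial rings by Lindel \cite{Lin95}.  In rank~$d$, with $d!$
invertible, Wiemers showed that a projective $R[t_1,\ldots,t_m]$-module
is cancellative if its reduction to~$R$ is \cite{Wie}.  In smaller
ranks, attention has centered on the special case of stably free
modules, which is the subject of questions of Suslin and Swan; see
\cite{Roi,RaoB} for results under bounds on the dimension, and
\cite{Lam} for a survey.

We are concerned with arbitrary projective modules, which need not be
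extended from~$R$ even stably.  Quillen's patching theorem, which
localizes the stably free case, does not compare two such modules.

\subsection{The classification}

Write $\Vect_r(A)$ for the set of isomorphism classes of projective
$A$-modules of rank~$r$, and $\lambda^i$ for the exterior power
operations on~$K_0(A)$.  Our main result is Theorem~\ref{t:graded}.

\begin{Theorem*}
Let $A$ be a graded $\QQ$-algebra and $r \geq 1$.  The map $P \mapsto
(P_0,[P])$ is a bijection from $\Vect_r(A)$ to the set of pairs
$(M,\xi) \in \Vect_r(A_0) \times K_0(A)$ such that
\[
  \xi_0 = [M] \qquad\text{and}\qquad \lambda^i \xi = 0 \text{ for all }
  i > r.
\]
\end{Theorem*}

The next statement collects Corollaries~\ref{c:cancel}, \ref{c:split}
and~\ref{c:K1}.  As usual, $E_n(A)$ is the group generated by the
elementary $n \times n$ matrices.

\begin{Corollary*}
Let $A$ be a graded $\QQ$-algebra, and $P$ a projective $A$-module of
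positive rank.
\begin{enumerate}
\item $P$ is cancellative if and only if $P_0$ is.
\item $P$ has a free summand of rank one if and only if $P_0$ has one
  and $\sum_i (-1)^i [\bigwedge^i P] = 0$ in~$K_0(A)$.
\item For $n \geq 3$, a matrix $g \in GL_n(A)$ lies in $E_n(A)$ if and
  only if $g_0 \in E_n(A_0)$ and $g$ is trivial in~$K_1(A)$.
\end{enumerate}
\end{Corollary*}

In particular, the cancellation theorem of Bass and the injective
stability theorem of Vaserstein \cite{Vas} hold with $\dim A_0$ in
place of $\dim A$, the latter for $n \geq 3$.  This applies, for
instance, to Rees algebras, symmetric algebras, and associated graded
rings.

\subsection{Monoid rings}

Gubeladze extended the Quillen--Suslin theorem to seminormal monoid
rings \cite{Gub88}.  He later proved that surjective stability
for~$K_1$ holds over the ring $R[\Sigma]$ of any cancellative
monoid~$\Sigma$, in the same range as for polynomial rings
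\cite{Gub18}.  The injective half was left open there.  The following
is Theorem~\ref{t:monoid}.

\begin{Theorem*}
Let $R$ be a noetherian $\QQ$-algebra of dimension~$d$, and $\Sigma$ a
commutative cancellative monoid.  Every projective $R[\Sigma]$-module
of rank greater than~$d$ is cancellative, and
\[
  GL_n(R[\Sigma])/E_n(R[\Sigma]) \cong K_1(R[\Sigma])
  \quad\text{for } n \geq \max(3,d+2).
\]
\end{Theorem*}

\subsection{Rigidity}

Vector bundles on smooth affine schemes can be studied by
$\Aff^1$-obstruction theory, following Morel \cite{Mor} and
Asok--Fasel \cite{AF}.  To reach a singular scheme $X = \Spec R$, we
embed it in a smooth scheme~$Y$ and extend bundles from $X \times
\Aff^1$ to its \'etale neighborhoods in $Y \times \Aff^1$.  Studying a
singular scheme through its maps to smooth ones is an established
device; see \cite{Ful75} and \cite[Appendix~A]{EHKSY}.

A theorem of Asok, Fasel and Hopkins \cite{AFH} implies that, once
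Chern classes have been accounted for, all obstructions become torsion
over~$\QQ(\sqrt{-1})$.  Almost none of these obstruction groups has
been computed.  Theorems~\ref{t:rigid} and~\ref{t:twisted} make it
unnecessary to compute them: such an obstruction, if it vanishes along
$t = 0$, vanishes on a smaller neighborhood.

The model for these theorems is Suslin's rigidity theorem \cite{Sus83},
in the form that uses relative Picard groups \cite{SV}.  Ananyevskiy
and Druzhinin \cite{AD} extended it to framed transfers over henselian
local rings, with the torsion hypothesis that we also use.  In our
situation the base is not local, and the two sections being compared do
not agree on the closed subscheme.  The geometric input that replaces
this is Lemma~\ref{l:compact}: every neighborhood of $X \times \Aff^1$
can be shrunk to a relative curve with a good compactification.  We
pass from motivic spectra to unstable homotopy sheaves by a theorem of
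Bachmann \cite{Bac}.  The argument needs every prime to be invertible,
and we make no claim in positive or mixed characteristic.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Neighborhoods of cylinders}\label{s:nbhd}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \dfn{smooth scheme} is a smooth separated scheme of finite type
over~$\QQ$.  Throughout Sections~\ref{s:nbhd}--\ref{s:chern} we fix a
smooth affine scheme $Y = \Spec B$ and a closed subscheme $X = \Spec
R$, where $R = B/I$.  The coordinate on the second factor of $Y \times
\Aff^1$ is~$t$.

\subsection{Pointed neighborhoods}

A \dfn{neighborhood} is an affine scheme~$U$ with an \'etale map to $Y
\times \Aff^1$ that is an isomorphism over $X \times \Aff^1$.  To
\dfn{shrink}~$U$ is to replace it by a neighborhood mapping to~$U$ over
$Y \times \Aff^1$.  Let $U_0 \subset U$ be the zero scheme of~$t$; it
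is \'etale over~$Y$.  Call $U$ \dfn{pointed} if it comes with a
retraction $p: U \to U_0$ over~$Y$.  In that case $(p,t): U \to U_0
\times \Aff^1$ is \'etale, so $U$ is also a neighborhood for the pair
$X \subset U_0$.

\begin{Lemma}\label{l:nbhd}\mbox{}
\begin{enumerate}
\item Every neighborhood can be shrunk to a pointed one.
\item Every projective $R[t]$-module extends to a vector bundle on some
  neighborhood.
\item Two vector bundles on~$U$ that are isomorphic on $X \times
  \Aff^1$ become isomorphic after shrinking~$U$.  So do two vector
  bundles on~$U_0$ that are isomorphic on~$X$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) In the neighborhood $U \times_Y U_0$, the zero scheme of~$t$ is
$U_0 \times_Y U_0$.  This is the disjoint union of the diagonal and a
closed subscheme~$C$ that misses $X \times \Aff^1$.  Invert a function
that is $0$ on~$C$, and is $1$ on the diagonal and on $X \times
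\Aff^1$.  The second projection is then the retraction.

(b), (c) The rings $\cO(U)$ form a filtered system whose colimit is the
henselization of $B[t]$ along~$I$.  The colimit of the rings $\cO(U_0)$
is its quotient by~$t$, which is also henselian along~$I$.  Reduction
along a henselian ideal is bijective on isomorphism classes of
projective modules \cite[Tag~0D4A]{Stacks}.
\end{proof}

\subsection{Compactification}

For the rest of this section, $U$ is pointed.  We write $S = U_0$ when
it serves as the base of the smooth relative curve $p: U \to S$, and $O
= U_0$ when it serves as a divisor on that curve.  The next proof uses
the standard method for contracting components of fibers; compare
\cite[Section~6.7]{BLR}.

\begin{Lemma}\label{l:compact}
There is an open set $U' \subset U$ containing $O$ and $X \times
\Aff^1$, and an open immersion of\/~$U'$ into a projective
$S$-scheme~$W$, such that $O$ is an ample Cartier divisor on~$W$ and $D
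= W \minus U'$ is finite over~$S$.
\end{Lemma}
\begin{proof}
By Zariski's main theorem, $U$ is open in a scheme $W_1$ that is finite
over~$\PP^1_S$.  The section~$O$ is closed in~$W_1$, and it is a
Cartier divisor there.  Since $O$ is affine, the maps
\[
  H^1\big(W_1,\cO((n-1)O)\big) \to H^1\big(W_1,\cO(nO)\big)
\]
are surjective.  These are noetherian $\cO(S)$-modules, so the maps are
bijective for large~$n$.  For such~$n$, the generator $t^{-n}$ of
$\cO(nO)|_O$ lifts to a global section of~$\cO(nO)$.  This section
defines a morphism $\varphi: W_1 \to \PP^1_S$ with $\varphi^*(\infty) =
nO$.

Let $W_1 \to W \to \PP^1_S$ be the Stein factorization of~$\varphi$.
The open set $W_1^\circ$ on which $\varphi$ is quasi-finite maps
isomorphically to an open subset of~$W$, again by Zariski's main
theorem.  It contains~$O$.  It also contains $X \times \Aff^1$: for $x
\in X$, the fiber $U_x$ is an affine line, it is open in the fiber
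of~$W_1$, and $\varphi$ is nonconstant on it, having a pole at the
origin only.

Set $U' = U \cap W_1^\circ$.  The divisor $nO$ on~$W$ is the pullback
of~$\infty$ under a finite map, so it is ample and its complement is
affine.  The closed set~$D$ is proper over~$S$ and lies in that
complement, so it is finite over~$S$.
\end{proof}

\subsection{A homotopy between sections}

A map of neighborhoods $\sigma: T \to U$ makes $T$ into an $S$-scheme.
The curve $U_T = U \times_S T$ over~$T$ then has two sections: the zero
section~$O_T$ and the graph~$\Gamma$ of~$\sigma$.  We show that for
small~$T$ they are homotopic up to $\ell$-th powers.

\begin{Proposition}\label{p:homotopy}
Let $\ell \geq 1$.  There exist a map of neighborhoods $\sigma: T \to
U$, an open set $V \subset U_T$ containing $O_T$ and~$\Gamma$, and a
function $g$ on $V \times \Aff^1$, with restrictions $g_0$ and~$g_1$ to
$V \times 0$ and $V \times 1$, such that the following hold.
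\begin{enumerate}
\item The zero scheme of~$g$ is finite over $T \times \Aff^1$.
\item $g_0 = t^n$ for some $n \geq 1$.
\item The zero scheme of~$g_1$ is a disjoint union $\Gamma \sqcup Z$.
  On some open set containing~$Z$ we have $g_1 = \nu q^\ell$, with $q$
  a function and $\nu$ a unit.
\end{enumerate}
\end{Proposition}
\begin{proof}
All of the data and conditions are of finite presentation.  It
therefore suffices to construct them when $T$ is the limit of all
neighborhoods.  This is a noetherian affine scheme, henselian along
$T_X = \Spec R[a]$, where $a = \sigma^*t$.  Take $U'$, $W$ and~$D$ from
Lemma~\ref{l:compact}, and set $V = U'_T$.  Every closed point of~$T$
lies in~$T_X$, so $\Gamma \subset V$.

Let $\Pic(W_T,D_T)$ be the group of line bundles on~$W_T$ with a
trivialization on~$D_T$, and let $j: V \to W_T$ be the inclusion.  The
Kummer sequence for the sheaf of units that equal~$1$ on~$D_T$ gives an
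exact sequence of \'etale cohomology groups \cite{SV}
\begin{equation}\label{e:kummer}
  H^1(W_T,j_!\mu_\ell) \to \Pic(W_T,D_T) \xrightarrow{\ \ell\ }
  \Pic(W_T,D_T) \to H^2(W_T,j_!\mu_\ell),
\end{equation}
compatibly with base change.  Over~$T_X$, the curve $V$ is the affine
line, whose compactly supported cohomology with coefficients
in~$\mu_\ell$ is $\ZZ/\ell$ in degree~$2$ and zero otherwise.  The
cohomology of a torsion sheaf on~$T$ agrees with that of its
restriction to~$T_X$ \cite{Gab}.  By proper base change, therefore,
\[
  H^2(W_T,j_!\mu_\ell) = H^0(T_X,\ZZ/\ell) = H^0(X,\ZZ/\ell),
\]
where $X$ is embedded in~$T_X$ as $\{a = 0\}$.  Over this copy of~$X$
the sections $O_T$ and~$\Gamma$ coincide.  Hence the class of $\cO(O_T
- \Gamma)$, with its natural trivialization on~$D_T$, maps to zero
in~\eqref{e:kummer}.  Choose $\cM \in \Pic(W_T,D_T)$ and an isomorphism
\[
  \cM^{\otimes\ell} \cong \cO(O_T - \Gamma)
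\]
that respects the trivializations.

We claim that $\cM$ is trivial on $V \times_T T_X = \Spec R[a,t]$.  Its
$\ell$-th power is trivial there, because the two sections are defined
by $t$ and $t - a$.  Since $H^1(-,\mu_\ell)$ is homotopy invariant, the
restriction of~$\cM$ is extended from~$R$.  It is thus enough to check
the claim over $X = \{a = 0\}$.  There $\cM$ is an $\ell$-torsion
element of $\Pic(W_X,D_X)$, and it is zero because $H^1(W_X,j_!\mu_\ell)
= 0$.  This proves the claim.  By Nakayama's lemma we deduce:
\begin{itemize}
\item[$(*)$] each bundle $\cM(NO_T)$ is trivial on every closed
  subscheme of~$V$ that is finite over~$T$.
\end{itemize}

As $O_T$ is ample, for large~$N$ there is a section $s$ of $\cM(NO_T)$
that equals~$1$ on~$D_T$ and, by~$(*)$, vanishes nowhere on~$\Gamma$.
Put $n = \ell N + 1$.  View $f = s^\ell$ as a section of $\cO(nO_T -
\Gamma) \subset \cO(nO_T)$.  If $u$ is the coordinate on~$\Aff^1$, the
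section
\[
  uf + (1-u)
\]
of $\cO(nO_T)$ on $W_T \times \Aff^1$ equals~$1$ on $D_T \times
\Aff^1$.  Its zero scheme is proper over $T \times \Aff^1$ and is
contained in the affine scheme $U_T \times \Aff^1$, so it is finite
over $T \times \Aff^1$.  The function $g = t^n(uf + 1 - u)$ on $V
\times \Aff^1$ has the same zero scheme, and so satisfies (a) and~(b).

The zero scheme of~$g_1$ is the disjoint union of~$\Gamma$ and the zero
scheme~$Z$ of~$s^\ell$.  By $(*)$ and ampleness, some $\cM(N'O_T)$ has
a global section that vanishes nowhere on~$Z$.  Hence $\cM$ is trivial
on an open subset of $V \minus \Gamma$ containing~$Z$.  There $s$
becomes a function~$q$, and (c) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity along cylinders}\label{s:rigid}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our references for $\Aff^1$-homotopy theory are \cite{MV,Mor04,Mor}.
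For a motivic spectrum~$E$ over~$\QQ$ and a smooth scheme~$V$, write
$E(V)$ for the group of maps $\Sigma^\infty_{\PP^1} V_+ \to E$ in the
stable motivic homotopy category.  It is a module over the
Grothendieck--Witt ring of~$\QQ$.  Let $h = \langle 1 \rangle + \langle
-1 \rangle$ be the hyperbolic form.  The self-map $w \mapsto w^\ell$ of
$\Aff^1/(\Aff^1 \minus 0)$ has degree $\ell_\epsilon =
\sum_{i=0}^{\ell-1} \langle (-1)^i \rangle$; in particular
$(2N)_\epsilon = Nh$.

\subsection{Transfers}

We recall Voevodsky's construction of framed transfers \cite{GP} in the
case that we need.  Let $U$ be a pointed neighborhood and $S = U_0$.
Being affine and \'etale over~$\Aff^1_S$, the scheme~$U$ is cut out of
some $\Aff^{m+1}_S$ by $m$ equations $e = (e_1,\ldots,e_m)$ with
independent differentials.  Since $U$ is smooth over~$S$, there is an
\'etale map $\mathcal U \to \Aff^{m+1}_S$, an isomorphism over~$U$,
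with an $S$-retraction $\rho: \mathcal U \to U$ \cite{Elk}.  Fix these
choices.

Let $T$ be a smooth scheme with a map to~$S$.  Let $V \subset U_T$ be
open, and let $g$ be a function on~$V$ whose zero scheme~$Z$ is finite
over~$T$.  Then $Z$ is closed in $\PP^{m+1}_T$ and misses the
hyperplane at infinity.  The scheme $\mathcal V = \rho_T^{-1}(V)$ is
\'etale over $\PP^{m+1}_T$, and the preimage of~$Z$ in it is a copy
of~$Z$, cut out by $g\rho$ and~$e$.  We get maps of pointed Nisnevich
sheaves
\[
  \frac{\PP^{m+1}_T}{\PP^m_T}
  \longrightarrow \frac{\PP^{m+1}_T}{\PP^{m+1}_T \minus Z}
  \cong \frac{\mathcal V}{\mathcal V \minus Z}
  \xrightarrow{(\rho,\,g\rho,\,e)}
  \frac{V \times \Aff^{m+1}}{V \times (\Aff^{m+1} \minus 0)}.
\]
The two ends are the $(m+1)$-fold $\PP^1$-suspensions of $T_+$
and~$V_+$.  The composite therefore defines a \dfn{transfer} $\tau_g:
E(V) \to E(T)$.

\begin{Lemma}\label{l:transfer}\mbox{}
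\begin{enumerate}
\item $\tau_g$ commutes with base change in~$T$, and with restriction
  to open subsets of\/~$V$ that contain~$Z$.
\item If $Z = Z_1 \sqcup Z_2$, then $\tau_g$ is the sum of the
  transfers for $V \minus Z_1$ and $V \minus Z_2$.
\item If $\nu$ is a unit on~$V$, then $\tau_{\nu g^\ell}(\alpha) =
  \tau_g(\langle\nu\rangle \ell_\epsilon \alpha)$.  Here
  $\langle\nu\rangle$ is the automorphism of $E(V)$ induced by
  multiplication by~$\nu$ on $V \times \Aff^1$.
\item If $Z$ is, as a scheme, the image of a section $\sigma: T \to V$,
  then $\tau_g(\alpha) = 0$ if and only if $\sigma^*\alpha = 0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is clear from the construction.  In~(b), the middle term is
the wedge of the corresponding terms for $Z_1$ and~$Z_2$.  In~(c), the
last map for $\nu g^\ell$ is the last map for~$g$ followed by $w
\mapsto \nu w^\ell$ in the first coordinate of~$\Aff^{m+1}$.  In~(d),
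the first map is an equivalence, since $\PP^{m+1}_T \minus Z$ is a line
bundle over~$\PP^m_T$.  The last map is transverse to $V \times 0$.
Homotopy purity \cite{MV} identifies it with a map of Thom spaces that
covers~$\sigma$ and is a linear isomorphism on fibers.  Hence $\tau_g$
is $\sigma^*$ followed by an automorphism of~$E(T)$.
\end{proof}

\subsection{Motivic spectra}

\begin{Theorem}\label{t:rigid}
Let $E$ be a motivic spectrum, $Y' \to Y$ any map of smooth schemes,
and $U$ a neighborhood.  Suppose that $\alpha \in E(U \times_Y Y')$
vanishes on $U_0 \times_Y Y'$, and that $Nh\alpha = 0$ for some $N \geq
1$.  Then $\alpha$ vanishes after shrinking~$U$.
\end{Theorem}
\begin{proof}
We may assume that $U$ is pointed.  Apply
Proposition~\ref{p:homotopy} with $\ell = 2N$, and pull back all of the
resulting data along $T' = T \times_Y Y' \to T$.  The scheme $T'$ is
smooth, because $T$ is smooth over~$Y$.  We also write $\alpha$ for its
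pullbacks under the projection $U_{T'} \to U \times_Y Y'$.

The class $\tau_g(\alpha)$ lies in $E(T' \times \Aff^1) = E(T')$, so
$\tau_{g_0}(\alpha) = \tau_{g_1}(\alpha)$.  We evaluate both sides by
Lemma~\ref{l:transfer}.  The left side is $\tau_t(n_\epsilon\alpha)$,
which is zero since $\alpha$ vanishes on the zero section.  The right
side is the sum of contributions from $Z$ and~$\Gamma$.  The
contribution from~$Z$ is $\tau_q(\langle\nu\rangle Nh\alpha) = 0$.  So
the contribution from~$\Gamma$ is zero, which means that
$\sigma^*\alpha = 0$ in~$E(T')$.
\end{proof}

Call a contravariant functor $H$ from smooth $Y$-schemes to abelian
groups \dfn{rigid} if, for every neighborhood~$U$, each element of
$H(U)$ that vanishes on~$U_0$ vanishes after shrinking~$U$.  Set $k =
\QQ(\sqrt{-1})$.

\begin{Corollary}\label{c:rigid}
Suppose that $E(V)$ is a torsion group for every smooth
$k$-scheme~$V$.  Then $U \mapsto E(U \times_Y Y')$ is rigid, for any
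map of smooth schemes $Y' \to Y$.
\end{Corollary}
\begin{proof}
For a smooth scheme~$V$, restriction $E(V) \to E(V_k)$ followed by the
\'etale transfer is multiplication by the trace form of~$k$ \cite{Hoy}.
This form is $\langle 2 \rangle + \langle -2 \rangle = h$.  Thus every
element of $E(V)$ is killed by some~$Nh$, and Theorem~\ref{t:rigid}
applies.
\end{proof}

\subsection{Twisted sheaves}

A Nisnevich sheaf $M$ of abelian groups on smooth schemes is
\dfn{strictly invariant} if all of its Nisnevich cohomology groups are
homotopy invariant.  Its \dfn{contraction} $M_{-1}$ sends $V$ to the
kernel of $M(V \times \Gm) \to M(V \times 1)$, and $M_{-c}$ is the
$c$-fold contraction.  Strictly invariant sheaves form an abelian
category, on which contraction is exact.  If $M_{-1} = 0$, then $M$ has
no higher cohomology on smooth schemes, because its Gersten resolution
is concentrated in degree zero \cite{Mor04,Mor}.

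One says that $M$ is a \dfn{homotopy module} if there are strictly
invariant sheaves $M = M^0, M^1, M^2, \ldots$ with $(M^{n+1})_{-1}
\cong M^n$.  In that case all of the functors $H^j(-,M_{-c})$ are
represented by motivic spectra.  An arbitrary~$M$ need not be a
homotopy module.  We use the following result, conjectured in \cite{BY}
and proved in \cite{Bac}.

\begin{Theorem}[Bachmann]\label{t:bachmann}
Let $M$ be a strictly invariant sheaf, and let $M^{(1)} \to M$ be the
first step in the homotopy coniveau tower of its Eilenberg--Mac Lane
$S^1$-spectrum.  Then the sheaf $\widehat M = \pi_0 M^{(1)}$ is a
homotopy module.
\end{Theorem}

\begin{Lemma}\label{l:represent}
For a strictly invariant sheaf~$M$, the functor $H^j(-,M_{-c})$ is
represented by a motivic spectrum whenever $c \geq 1$ or $j \geq 2$.
\end{Lemma}
\begin{proof}
By \cite{Lev}, the map $M^{(1)} \to M$ is the first effective cover, so
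it becomes an equivalence on taking $\Gm$-loops.  Taking $\Gm$-loops
contracts homotopy sheaves, so $\widehat M_{-1} \to M_{-1}$ is an
isomorphism.  This proves the case $c \geq 1$.  It also shows that the
kernel and cokernel of $\widehat M \to M$ have no higher cohomology.
Hence $H^j(-,\widehat M) = H^j(-,M)$ for $j \geq 2$.
\end{proof}

If $\Gm$ acts on~$M$ and $L$ is a line bundle on~$Y$, let $M(L)$ be the
sheaf on smooth $Y$-schemes obtained by twisting~$M$ by the torsor
of~$L$.

\begin{Theorem}\label{t:twisted}
Let $M$ be a strictly invariant sheaf with a $\Gm$-action, whose
restriction to smooth $k$-schemes is a torsion sheaf.  For every line
bundle $L$ on~$Y$ and every $j \geq 2$, the functor $U \mapsto
H^j(U,M(L))$ is rigid.
\end{Theorem}
\begin{proof}
We first observe that if $H' \to H \to H''$ is exact, and $H'$
and~$H''$ are rigid, then so is~$H$.  Indeed, let $\alpha \in H(U)$
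vanish on~$U_0$.  After shrinking, $U$ is pointed and $\alpha$ is the
image of some $\beta \in H'(U)$.  It is then also the image of $\beta -
p^*(\beta|_{U_0})$, which vanishes after further shrinking.

Choose open sets $\varnothing = Y^{(-1)} \subset Y^{(0)} \subset \cdots
\subset Y^{(d)} = Y$ such that $Z_c = Y^{(c)} \minus Y^{(c-1)}$ is
smooth of pure codimension~$c$, its normal bundle is trivial, and $L$
is trivial on an open set containing it.  This can be done inductively:
if $Y \minus Y^{(c-1)}$ has codimension at least~$c$, then the
conditions hold after deleting from it a closed set of codimension
greater than~$c$.  For $U$ smooth over~$Y$, localization and homotopy
purity give exact sequences
\[
  H^{j-c}(U \times_Y Z_c, M_{-c}) \to H^j(U \times_Y Y^{(c)}, M(L)) \to
  H^j(U \times_Y Y^{(c-1)}, M(L)),
\]
natural in~$U$.  The sheaves $M_{-c}$ have torsion cohomology on smooth
$k$-schemes.  So the left term is rigid for every $c \geq 0$, by
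Lemma~\ref{l:represent} and Corollary~\ref{c:rigid}.  The theorem
follows by induction on~$c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vector bundles and Chern classes}\label{s:chern}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, homotopy classes, fibers and homotopy sheaves are
taken in the $\Aff^1$-homotopy category.  For a smooth affine
scheme~$V$, the set $[V,BGL_r]$ is the set of isomorphism classes of
vector bundles of rank~$r$ \cite{Mor,AHW}.  The motivic
Eilenberg--Mac Lane space $K(\ZZ(i),2i)$ represents the Chow
group~$\CH^i$.  Thus the Chern classes define a map
\begin{equation}\label{e:chern}
  BGL_r \longrightarrow \cK_r = \prod_{i=1}^r K(\ZZ(i),2i).
\end{equation}
Let $F_r$ be its fiber.

\subsection{The fiber of the Chern class map}

Let $\kappa_r: \Aff^r \minus 0 \to K(\ZZ(r),2r-1)$ be the class whose
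boundary is the Thom class of~$\Aff^r$.

\begin{Theorem}[{\cite[Section~5]{AFH}}]\label{t:AFH}
Over a field in which $-1$ is a sum of squares, and for $r \geq 2$, the
map $\kappa_r$ induces isomorphisms on homotopy sheaves after tensoring
with~$\QQ$.
\end{Theorem}

\begin{Lemma}\label{l:fiber}
The space $F_r$ is simply connected, and its homotopy sheaves restrict
to torsion sheaves on smooth $k$-schemes.
\end{Lemma}
\begin{proof}
Both sides of~\eqref{e:chern} are connected with fundamental
sheaf~$\Gm$, and $c_1$ identifies these sheaves.  So $F_r$ is
connected.  Also $F_1$ is contractible.

Let $r \geq 2$.  The space $BGL_{r-1}$ is the complement of the zero
section in the universal bundle over~$BGL_r$, so the Thom class gives a
nullhomotopy of~$c_r$ on it.  We obtain a map of fiber sequences
\[
\begin{array}{ccccc}
  \Aff^r \minus 0 & \longrightarrow & BGL_{r-1} & \longrightarrow & BGL_r \\
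  \big\downarrow{\scriptstyle\kappa_r} && \big\downarrow && \big\downarrow \\
  K(\ZZ(r),2r-1) & \longrightarrow & \cK_{r-1} & \longrightarrow & \cK_r,
\end{array}
\]
and hence a fiber sequence $\Phi_r \to F_{r-1} \to F_r$, where $\Phi_r$
is the fiber of~$\kappa_r$.  The source and target of~$\kappa_r$ are
$(r-2)$-connected, and on $\pi_{r-1}$ it induces the surjection from
Milnor--Witt to Milnor $K$-theory \cite{Mor}.  Thus $\Phi_r$ is
connected.  Its homotopy sheaves are torsion over~$k$ by
Theorem~\ref{t:AFH}.  Both assertions now follow by induction from the
exact sequences $\pi_j F_{r-1} \to \pi_j F_r \to \pi_{j-1}\Phi_r$.
\end{proof}

\subsection{Obstruction theory}

The map \eqref{e:chern} has a Moore--Postnikov tower
\[
  BGL_r \to \cdots \to \cE_j \to \cE_{j-1} \to \cdots \to \cE_1 = \cK_r;
\]
see \cite[Appendix~B]{Mor} and \cite[Section~6.1]{AF}.  The sheaves
$\pi_j = \pi_j F_r$ for $j \geq 2$ are strictly invariant and carry an
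action of~$\Gm$.  Let $V$ be smooth, let $e: V \to \cE_{j-1}$ be a map,
and let $L$ be the line bundle classified by the induced map $V \to
K(\ZZ(1),2) = B\Gm$.  The following hold, naturally in~$V$.
\begin{itemize}
\item[(i)] There is a class in $H^{j+1}(V,\pi_j(L))$ that vanishes if
  and only if $e$ lifts to~$\cE_j$.
\item[(ii)] If $e$ lifts, then the components of the space of lifts
  form a torsor under $H^j(V,\pi_j(L))$.  The homotopy classes of paths
  between two lifts in the same component form a torsor under
  $H^{j-1}(V,\pi_j(L))$.
\item[(iii)] The map $[V,BGL_r] \to [V,\cE_j]$ is bijective for $j \geq
  \dim V$.
\end{itemize}

\begin{Theorem}\label{t:bundles}
Let $U$ be a pointed neighborhood, $G$ a vector bundle of rank~$r$
on~$U_0$, and $L = \det G$.  Let $c_i \in \CH^i(U)$ for $1 \leq i \leq
r$ be classes that restrict to $c_i(G)$, with $c_1 = c_1(p^*L)$.
\begin{enumerate}
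\item After shrinking~$U$, there is a vector bundle of rank~$r$ on~$U$
  whose Chern classes are the~$c_i$ and whose restriction to~$U_0$ is
  isomorphic to~$G$.
\item Any two such bundles become isomorphic after shrinking~$U$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Replace $Y$ by~$U_0$, so that $L$ is a line bundle on~$Y$.  The
functors $H^i(-,\pi_j(L))$ are rigid for $i,j \geq 2$, by
Lemma~\ref{l:fiber} and Theorem~\ref{t:twisted}.  We always shrink to
pointed neighborhoods, so the restriction maps
\begin{equation}\label{e:onto}
  H^i(U,\pi_j(L)) \to H^i(U_0,\pi_j(L))
\end{equation}
are surjective for all~$i$.  Shrinking does not raise the dimension.
By~(iii), it is therefore enough to climb finitely many stages of the
tower.  For a vector bundle~$P$, write $P^j$ for the induced map
to~$\cE_j$.

(a) We construct maps $e_j: U \to \cE_j$ lifting $e_1 =
(c_1,\ldots,c_r)$, such that $e_j|_{U_0}$ is homotopic to~$G^j$.
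Suppose that $e_{j-1}$ has been found, and choose a homotopy from
$e_{j-1}|_{U_0}$ to~$G^{j-1}$.  It makes $G^j$ into a lift of
$e_{j-1}|_{U_0}$.  The obstruction~(i) for $e_{j-1}$ thus vanishes
on~$U_0$, and by rigidity it vanishes after shrinking.  Choose a
lift~$e_j$.  By (ii) and~\eqref{e:onto} we can modify it so that its
restriction lies in the component of~$G^j$.

(b) Let $P$ and $Q$ be two such bundles.  Fix an isomorphism between
their restrictions to~$U_0$.  It induces compatible homotopies
$\theta_j$ from $P^j|_{U_0}$ to~$Q^j|_{U_0}$.  We construct homotopies
$\eta_j$ from $P^j$ to~$Q^j$ whose restrictions are homotopic, as
paths, to~$\theta_j$.

Some homotopy $\eta_1$ exists because the Chern classes agree.  Since
$\cK_r$ is a loop space and $U_0$ is a retract of~$U$, the restriction
$\mathrm{Map}(U,\cK_r) \to \mathrm{Map}(U_0,\cK_r)$ is surjective on
fundamental groups at every base point.  So we can arrange that
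$\eta_1$ restricts to~$\theta_1$.

Given $\eta_{j-1}$, use it to regard $Q^j$ as a second lift
of~$P^{j-1}$.  Over~$U_0$, the homotopy $\theta_j$ provides a path
between the lifts $P^j$ and~$Q^j$.  Their difference in
$H^j(U,\pi_j(L))$ thus vanishes on~$U_0$, and by rigidity it vanishes
after shrinking.  Choose a path between the two lifts over~$U$.  By
(ii) and~\eqref{e:onto} we can modify it so that it restricts, up to
homotopy, to the path provided by~$\theta_j$.  This gives~$\eta_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classification of projective modules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a graded ring~$A$, call a pair $(M,\xi) \in \Vect_r(A_0) \times
K_0(A)$ \dfn{admissible} if $\xi_0 = [M]$ and $\lambda^i\xi = 0$ for
all $i > r$.  The pair $(P_0,[P])$ is admissible for every $P \in
\Vect_r(A)$.

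\begin{Theorem}\label{t:graded}
Let $A$ be a graded $\QQ$-algebra and $r \geq 1$.  The map $P \mapsto
(P_0,[P])$ is a bijection from $\Vect_r(A)$ to the set of admissible
pairs.
\end{Theorem}

We first restate the condition on exterior powers.  Put $\lambda_s(\xi)
= \sum_i \lambda^i(\xi) s^i$ and $\gamma_s = \lambda_{s/(1-s)}$.  Then
\[
  \gamma_s(\xi - r) = (1-s)^r \lambda_{s/(1-s)}(\xi).
\]
So $\lambda_s(\xi)$ is a polynomial of degree at most~$r$ if and only
if $\gamma_s(\xi - r)$ is.  We can write $\xi - r = [N] - n$ for a
projective module~$N$ of some rank~$n$, and then $\gamma_s(\xi - r)$
has degree at most~$n$.  The condition therefore amounts to finitely
many equations,
\begin{equation}\label{e:gamma}
  \gamma^i(\xi - r) = 0 \quad\text{for } r < i \leq n.
\end{equation}

\begin{Proposition}\label{p:polynomial}
Theorem~\ref{t:graded} holds for $A = R[t]$, where $R$ is any
$\QQ$-algebra placed in degree zero.
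\end{Proposition}
\begin{proof}
Modules, isomorphisms, and finitely many relations in~$K_0$ are all
defined over some finitely generated subalgebra of~$R$.  So we may
assume that $R$ is finitely generated.  Embed $X = \Spec R$ in an
affine space~$Y$.

We next normalize determinants.  Let $J$ be a line bundle over $R[t]$
that is trivial at $t = 0$.  Its class in the \'etale cohomology group
$H^2(R[t],\mu_r) = H^2(R,\mu_r)$ vanishes, so $J$ has an $r$-th root.
Dividing the root by the extension of its value at $t = 0$, we get a
root that is trivial at $t = 0$.  Tensoring with a line bundle that is
trivial at $t = 0$ permutes both $\Vect_r(R[t])$ and the admissible
pairs, compatibly.  It is therefore enough to show that each admissible
pair $(M,\xi)$ with $\det\xi = \det M \otimes_R R[t]$ has exactly one
preimage.

By Lemma~\ref{l:nbhd}, there is a pointed neighborhood~$U$ with a
bundle $G$ on~$U_0$ extending~$M$ and a class $\tilde\xi \in K_0(U)$
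extending~$\xi$.  An equation in~$K_0$ of an affine scheme is witnessed
by an isomorphism of bundles.  So after shrinking we may assume that
\[
  \tilde\xi|_{U_0} = [G], \qquad \det\tilde\xi = p^*\det G, \qquad
  \gamma^i(\tilde\xi - r) = 0 \text{ for } i > r,
\]
the last by~\eqref{e:gamma}.  Theorem~\ref{t:bundles} applies to $G$
and the classes $c_i = c_i(\tilde\xi)$.

Suppose that $P$ and $Q$ both map to $(M,\xi)$.  After shrinking, they
extend to bundles on~$U$ that restrict to~$G$ and have
class~$\tilde\xi$.  By Theorem~\ref{t:bundles}(b), the extensions
become isomorphic on a smaller neighborhood.  Hence $P \cong Q$.

For existence, take $\tilde P$ from Theorem~\ref{t:bundles}(a).  By the
splitting principle, the component of degree~$i$ in the Chern character
of $\gamma^i(\tilde\xi - r)$ is $c_i(\tilde\xi)$.  So $c_i(\tilde\xi)$
is torsion for $i > r$.  Thus $\tilde P$ and $\tilde\xi$ have the same
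rank and the same rational Chern classes, and so the same Chern
character.  Since $U$ is smooth, the Chern character is an isomorphism
$K_0(U)_\QQ \cong \CH^*(U)_\QQ$ \cite{Ful}.  Hence $[\tilde P] -
\tilde\xi$ is torsion.  It vanishes on~$U_0$, so it vanishes after
shrinking, by Theorem~\ref{t:rigid} for the $K$-theory spectrum.  The
restriction of $\tilde P$ to $X \times \Aff^1$ then maps to $(M,\xi)$.
\end{proof}

The general case follows by the homotopy trick of Swan and Weibel (see
\cite{Lam}).

\begin{proof}[Proof of Theorem~\ref{t:graded}]
Let $\phi: A \to A[t]$ send $x \in A_i$ to~$xt^i$.  Setting $t = 1$
in~$\phi$ gives the identity, and setting $t = 0$ gives the composite
$A \to A_0 \to A$.

If $P$ and $Q$ have the same invariants, then $\phi_*P$ and $\phi_*Q$
have the same class in $K_0(A[t])$ and are isomorphic at $t = 0$.  They
are isomorphic by Proposition~\ref{p:polynomial} for $R = A$.  Setting
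$t = 1$ gives $P \cong Q$.

Now let $(M,\xi)$ be admissible.  By Proposition~\ref{p:polynomial}
there is a projective $A[t]$-module $P'$ of class $\phi_*\xi$ with
$P'/tP' \cong M \otimes_{A_0} A$.  The module $P = P'/(t-1)P'$ has
class~$\xi$.  The module $P' \otimes_{A[t]} A_0[t]$ has the same
invariants as $M[t]$, so it is isomorphic to $M[t]$, by the same
proposition for $R = A_0$.  Setting $t = 1$ gives $P_0 \cong M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability theorems}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $A$ is a nonzero graded $\QQ$-algebra, and $P$ is a
projective $A$-module of rank $r \geq 1$.

\subsection{Cancellation and splitting}

\begin{Corollary}\label{c:cancel}
$P$ is cancellative if and only if $P_0$ is.  In particular, $P$ is
cancellative if $A_0$ is noetherian and $r > \dim A_0$.
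\end{Corollary}
\begin{proof}
By Theorem~\ref{t:graded}, reduction is a bijection from the modules
stably isomorphic to~$P$ to the modules stably isomorphic to~$P_0$,
both taken up to isomorphism.  The second sentence follows from Bass's
theorem for~$A_0$.
\end{proof}

\begin{Corollary}\label{c:split}
$P$ has a free summand of rank one if and only if $P_0$ has one and
$\sum_i (-1)^i [\bigwedge^i P] = 0$ in~$K_0(A)$.
\end{Corollary}
\begin{proof}
Put $\xi = [P] - 1$.  Then $\lambda_s[P] = (1+s)\lambda_s(\xi)$.  So
the alternating sum $\lambda_{-1}[P]$ vanishes exactly when
$\lambda_s(\xi)$ is a polynomial of degree less than~$r$.  This shows
that the conditions are necessary.  Suppose that they hold.  If $r =
1$, then $[P] = 1$, and $P = \det P$ is free.  If $r \geq 2$, write
$P_0 = M \oplus A_0$.  The pair $(M,\xi)$ is admissible in rank $r-1$,
so it comes from a module~$P'$.  Now $P' \oplus A$ and~$P$ have the
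same invariants, so they are isomorphic.
\end{proof}

\begin{Example}
The condition in $K_0$ cannot be omitted, even when $r > \dim A_0$.
Let $A$ be the homogeneous coordinate ring of a smooth complex plane
quartic.  It is normal and graded, so $\Pic A = 0$, but $K_0(A) \neq
\ZZ$ \cite{Sri}.  Since $\dim A = 2$, Serre's splitting theorem yields
a projective module of rank~$2$ that is not free.  It has no free
summand of rank one, although its reduction is a vector space.
\end{Example}

\subsection{Elementary matrices}

\begin{Corollary}\label{c:K1}
Let $n \geq 3$ and $g \in GL_n(A)$.  If $g_0 \in E_n(A_0)$ and $g$ is
trivial in~$K_1(A)$, then $g \in E_n(A)$.
\end{Corollary}
\begin{proof}
Choose a graded surjection $C \to A$, where $C$ is a polynomial ring
over~$\QQ$ on a set of variables of nonnegative degrees.  The fiber
product $\Lambda = C \times_A C$ is a graded $\QQ$-algebra.  Let $P_g$
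be the projective $\Lambda$-module obtained by patching two copies
of~$C^n$ along~$g$ \cite[Sections~2--3]{Mil}.  Its class in
$K_0(\Lambda)$ is~$n$, because $g$ is trivial in~$K_1(A)$.  Its
reduction is patched along~$g_0$, which lifts to $E_n(C_0)$, so the
reduction is free.  By Theorem~\ref{t:graded}, $P_g$ is free.

This means that $g$ is a product of two matrices lifting to $GL_n(C)$,
so $g$ itself has a lift.  The determinant of the lift is a constant
that maps to $\det g = 1$.  Hence the lift lies in $SL_n(C)$, which
equals $E_n(C)$ by Suslin's theorem \cite{Sus77}.
\end{proof}

\begin{Example}
The bound $n \geq 3$ is sharp.  Over $\QQ[x,y]$, Cohn's matrix
\[
  \begin{pmatrix} 1+xy & x^2 \\ -y^2 & 1-xy \end{pmatrix}
\]
reduces to the identity and is trivial in~$K_1$, but it is not
elementary \cite{Cohn}.
\end{Example}

\subsection{Monoid rings}

\begin{Theorem}\label{t:monoid}
Let $R$ be a noetherian $\QQ$-algebra of dimension~$d$, and $\Sigma$ a
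commutative cancellative monoid.
\begin{enumerate}
\item Every projective $R[\Sigma]$-module of rank greater than~$d$ is
  cancellative.
\item The map $GL_n(R[\Sigma])/E_n(R[\Sigma]) \to K_1(R[\Sigma])$ is
  bijective for $n \geq \max(3,d+2)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Gubeladze proved that $E_n(R[\Sigma])$ acts transitively on unimodular
rows for $n \geq \max(3,d+2)$ \cite{Gub18}.  This gives the
surjectivity in~(b).  For the other assertions we may assume that
$\Sigma$ is finitely generated.

Let $\Delta$ be the cone spanned by~$\Sigma$ in $\Sigma^{\rm gp}
\otimes \mathbb R$.  Choose an integral linear form that is nonnegative
on~$\Delta$ and vanishes there only on $\Delta \cap -\Delta$.  It
grades $R[\Sigma]$.  If $m \in \Sigma$ has degree zero, then $jm + m'$
is torsion in $\Sigma^{\rm gp}$ for some $j \geq 1$ and $m' \in
\Sigma$, so $m$ is invertible in~$\Sigma$.  The degree zero subring is
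therefore the group ring of the finitely generated group
$\Sigma^\times$ of units.  This is a Laurent polynomial ring over
$R[\Sigma^\times_{\rm tors}]$, which is noetherian of dimension~$d$.

Over such a Laurent polynomial ring, modules of rank at least
$\max(2,d+1)$ are cancellative \cite{Lin95}, as are modules of rank
one, and $GL_n/E_n \to K_1$ is injective for $n \geq \max(3,d+2)$
\cite{Sus77}.  Corollaries~\ref{c:cancel} and~\ref{c:K1} carry these
statements over to $R[\Sigma]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
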